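\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\newcommand{\E}{\mathsf{E}}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\qi}{\mathrm{qi}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{center}
{\bf On the Khintchine inequality for $p$-Sidon systems of characters.\\[5mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Key words}: $p$-Sidon set, $p$-Rider set, $\Lambda(q)$-set, Rademacher chaos, combinatorial dimension, symmetric space, entropy.

{\bf Abstract}: We prove that, for every $1\le p<2$, each $p$-Sidon set of characters of a compact abelian group is a $\Lambda(q)$-set for all $q<\infty$. The same is true for $p$-Rider sets. The $\Lambda(q)$-constants grow at most as $q^{\alpha/2+\varepsilon}$, where $\alpha=p/(2-p)$, and the exponent $\alpha/2$ is the best possible. As a consequence, the growth exponent of the Khintchine constants of an arbitrary system of characters is determined by its arithmetic dimension, which for a fractional Rademacher chaos is Blei's combinatorial dimension.

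\section{Introduction}
\label{Intro}

By the Khintchine inequality, the $L_q$-norm of a Rademacher sum exceeds its $L_2$-norm at most $\sqrt q$ times. Bonami \cite{Bonami} showed that for the chaos $\{r_{j_1}r_{j_2}\cdots r_{j_d}\}_{j_1>\dots>j_d}$ the corresponding factor has order $q^{d/2}$. Blei \cite{Blei79,Blei84,Blei} then discovered that the exponent is governed by the density of the index set rather than by the order. Namely, if a set $\mathcal A\subset\mathbb N^d$ has at most $Cn^\alpha$ points in each box $B_1\times\dots\times B_d$ with sides of cardinality $n$, then
\begin{equation}\label{blei}
\Big\|\sum_{(j_1,\dots,j_d)\in\mathcal A}a_{j_1,\dots,j_d}r_{j_1}\cdots r_{j_d}\Big\|_q\le C'q^{\alpha/2}\|a\|_2,\qquad q\ge2,
\end{equation}
where $C'$ depends on $C$ and $d$. This estimate underlies the work of Astashkin and Lykov \cite{AL} on unconditionality of fractional chaos in symmetric spaces. For a chaos of a fixed order, even two-sided moment estimates are now available \cite{Meller}.

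All these results rely on the product structure of the chaos. However, a chaos is just a set of characters of the Cantor group, and it is natural to ask what replaces \eqref{blei} for a general set $\Lambda$ of characters of a compact abelian group. We denote by $K_\Lambda(q)$ the least constant such that
$$
\|f\|_q\le K_\Lambda(q)\|f\|_2
$$
for all polynomials $f$ with spectrum in $\Lambda$. If $q>2$ and $K_\Lambda(q)<\infty$, then $\Lambda$ is called a $\Lambda(q)$-set.

In dimension one the answer is classical. Rudin \cite{Rudin} proved that $K_\Lambda(q)\le C\sqrt q$ for every Sidon set. Pisier \cite{Pisier78,Pisier83} proved the converse and described Sidon sets in arithmetic terms. The higher-dimensional counterparts of Sidon sets are the $p$-Sidon sets, defined by the inequality $\|\widehat f\|_p\le C\|f\|_\infty$, $1\le p<2$. They were introduced by Bo\.zejko and Pytlik \cite{BP} and by Edwards and Ross \cite{ER}. A chaos satisfying the above density condition is $p$-Sidon with $p=2\alpha/(\alpha+1)$ \cite[Chapter~XIII]{Blei}.

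For a general $p$-Sidon set, Rudin's argument bounds $\|f\|_q$ only by $C\sqrt q\,\|\widehat f\|_r$, where $r=2p/(3p-2)$ \cite{ER}. This is smaller than $2$ as soon as $p>1$. Rodr\'{\i}guez-Piazza \cite{RP} showed that the latter estimate characterizes the formally wider class of $p$-Rider sets (for the relation between the two classes see \cite{LR}). In additive combinatorics, estimates of the same strength are known as Chang's lemma \cite{Chang}, which was refined by Bloom \cite{Bloom}. They do not give a bound in terms of $\|f\|_2$. Whether a $p$-Sidon set must be a $\Lambda(q)$-set for even one value $q>1$ is recorded as an open problem by Li, Queff\'elec and Rodr\'{\i}guez-Piazza \cite[Introduction]{LQR}.

In this paper the problem is solved in the affirmative for the whole range $1<p<2$. Theorem~\ref{main} states that every $p$-Rider set, and hence every $p$-Sidon set, satisfies
$$
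K_\Lambda(q)\le C_\varepsilon q^{\alpha/2+\varepsilon},\qquad \alpha=\frac p{2-p},
$$
for each $\varepsilon>0$. Thus, up to an arbitrarily small loss in the exponent, inequality \eqref{blei} needs no product structure. It follows that the growth exponent of $K_\Lambda(q)$ equals half of an arithmetic dimension of $\Lambda$, for every set of characters (Corollary~\ref{dim}). We also locate the critical exponential Orlicz space for an arbitrary subsystem of the Walsh system (Corollary~\ref{symm}).

The proof is information-theoretic. The $2k$th moment of a polynomial is expressed through the entropy of a random $k$-tuple of characters. For tuples with independent coordinates the required bound is easy (Proposition~\ref{indep}). The main work is to show that an extremal tuple can be replaced by a conditionally independent one (Propositions~\ref{reduction} and \ref{sparse}).

Several tools are borrowed. The passage from norms to entropies is the duality used in \cite{CC}. Conditionally independent copies come from the entropic sumset calculus \cite{Tao}, and the study of an extremizer of a penalized entropy functional is inspired by \cite{GGMT}. Removing correlations by conditioning on several coordinates is the pinning argument of \cite{Montanari,RT}. We also use inequalities of Kaimanovich--Vershik \cite{KV} and Marton \cite{Marton}.

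\section{Preliminaries}

Throughout, $G$ is a compact abelian group with normalized Haar measure, and $\Gamma$ is its dual group, written additively. All logarithms are natural, and $\log_+t=\max(\log t,0)$.

\subsection{Thin sets and their dimension}

\begin{defin}
Let $1\le p<2$. A set $\Lambda\subset\Gamma$ is {\it $p$-Sidon} if $\|\widehat f\|_p\le C\|f\|_\infty$ for all polynomials $f$ with spectrum in $\Lambda$. It is {\it $p$-Rider} if, for the same polynomials,
$$
\|\widehat f\|_p\le C\,\E\Big\|\sum_\gamma\varepsilon_\gamma\widehat f(\gamma)\gamma\Big\|_\infty,
$$
where $\varepsilon_\gamma$ are independent random signs.
\end{defin}

Clearly, a $p$-Sidon set is $p$-Rider. A finite set $B\subset\Gamma$ is {\it quasi-independent} if it admits no nontrivial relation $\sum_{\gamma\in B}\theta_\gamma\gamma=0$ with $\theta_\gamma\in\{0,\pm1\}$. We write $\qi(A)$ for the largest cardinality of a quasi-independent subset of $A$. The following result is due to Rodr\'{\i}guez-Piazza \cite{RP} (see also \cite[Section~4]{LLQR}).

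\begin{theoremA}
Let $1\le p<2$, $\alpha=p/(2-p)$ and $1/r=1-1/(2\alpha)$. For $\Lambda\subset\Gamma$ the following conditions are equivalent:\\
(a) $\Lambda$ is a $p$-Rider set;\\
(b) $|A|\le C(1+\qi(A))^\alpha$ for some $C$ and all finite $A\subset\Lambda$;\\
(c) for some $C_0$, all $q\ge2$ and all polynomials $f$ with spectrum in $\Lambda$,
\begin{equation}\label{ER}
\|f\|_q\le C_0\sqrt q\,\|\widehat f\|_r;
\end{equation}
(d) inequality \eqref{ER} holds, with some $C_0$, for all $f=\sum_{\gamma\in A}\gamma$ with finite $A\subset\Lambda$.
\end{theoremA}

\begin{defin}
The {\it dimension} $\dim\Lambda\in[1,\infty]$ is the infimum of those $\alpha\ge1$ for which condition (b) holds.
\end{defin}

For the Walsh system, $\qi(A)$ is the rank of $A$ over the field of two elements. If $A$ lies in the chaos of order $d$ and involves exactly $n$ Rademacher functions, then $n/d\le\qi(A)\le n$. Therefore, for an infinite fractional chaos, $\dim\Lambda$ coincides with the combinatorial dimension of its index set.

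\subsection{Entropy}

All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, and we use their standard properties without comment. In particular,
\begin{equation}\label{gibbs}
H(Y)+\E\log b(Y)\le\log\sum_yb(y)
\end{equation}
for every nonnegative function $b$.

If $\xi=\log\big(\Pb(Y=y\,|\,F)/\Pb(Y=y)\big)$, evaluated at $y=Y$, then $\E\xi=I(Y;F)$ and $\E\max(-\xi,0)\le1$. Hence
\begin{equation}\label{tail}
\Pb(\xi>t)\le(I(Y;F)+1)/t,\qquad t>0.
\end{equation}

An {\it $n$-tuple} is a random vector $X=(X_1,\dots,X_n)$ with coordinates in $\Gamma$. We put $\Sigma X=X_1+\dots+X_n$ and
$$
T(X)=\sum_iH(X_i)-H(X),
$$
$$
D(X)=H(X|\Sigma X)-T(X)=2H(X)-H(\Sigma X)-\sum_iH(X_i).
$$
The quantities $T(X|F)$ and $D(X|F)$ are obtained by conditioning all entropies on $F$. Any inequality proved below for tuples may be applied to conditional distributions and then averaged.

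Let $\Xi,U_1,\dots,U_n$ be independent random elements of an abelian group. The Kaimanovich--Vershik inequality \cite{KV} states that
$$
H(\Xi+\Sigma U)-H(\Xi)\le\sum_l\big(H(\Xi+U_l)-H(\Xi)\big).
$$
Since $H(\Sigma U)=H(\Xi+\Sigma U)-H(\Xi)+H(\Xi|\Xi+\Sigma U)$, it can be rewritten as
\begin{equation}\label{KV}
H(U|\Sigma U)\ge\sum_lH(U_l|U_l+\Xi)-H(\Xi|\Xi+\Sigma U).
\end{equation}

Marton's inequality \cite{Marton} states that every $n$-tuple $X$ can be coupled with a tuple $\widehat X$ having the same marginals and independent coordinates so that
\begin{equation}\label{marton}
\E\,|\{i:X_i\ne\widehat X_i\}|\le\sqrt{nT(X)/2}.
\end{equation}

The next statement will allow us to pass from a tuple to a part of it.

\begin{prop}\label{split}
Let $X=(R,B)$ be an $n$-tuple, where $B$ consists of $j$ coordinates. There is a $(2n-j)$-tuple $Y$, formed by $R$ and a tuple distributed as $X$, such that
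\begin{equation}\label{split1}
H(B|R,\Sigma X)-T(B)\ge2D(X)-D(Y),\qquad T(Y)\le2T(X)-T(B).
\end{equation}
Moreover, $H(B|R,\Sigma X)-T(B)\le D(B)$.
\end{prop}

\begin{proof}
Let $X'$ be a conditionally independent copy of $X$ given $\Sigma X$. Next, let $(\widetilde R,\widetilde X')$ be a conditionally independent copy of $(R,X')$ given $B$. The tuples $Y=(R,\widetilde X')$ and $\widetilde Y=(\widetilde R,X')$ are equidistributed, and both have the sum $\Sigma R+\Sigma\widetilde R+\Sigma B$. Therefore
\begin{align*}
2H(Y)-H(\Sigma Y)&\ge H(Y,\widetilde Y)\ge H(R,X')+H(R,X'|B)\\
&=2H(X,X')-H(B|R,\Sigma X)-H(B).
\end{align*}
Here $H(X,X')=2H(X)-H(\Sigma X)$. Subtracting the entropies of the coordinates gives the first inequality in \eqref{split1}. Further,
$$
T(Y)=T(R)+T(X)+I(R;\widetilde X')\le T(R)+T(X)+I(R;B)=2T(X)-T(B).
$$
The last assertion holds because $\Sigma B$ is a function of $(R,\Sigma X)$.
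\end{proof}

\subsection{Even moments and entropy}
\label{moments}

Fix a finite nonempty set $\Lambda\subset\Gamma\setminus\{0\}$ and a number $\beta>1$, and put
$$
\mu=\max_{k\in\mathbb N}\big(2\log K_\Lambda(2k)-\beta\log k\big)\ge0,\qquad\omega(k)=\mu+\beta\log k.
$$
Thus $K_\Lambda(2k)^2\le e^{\omega(k)}$. Our eventual task is to bound $\mu$ independently of $|\Lambda|$.

For a finitely supported function $a\ge0$ on $\Gamma$ let $f_a=\sum_\gamma a(\gamma)\gamma$. If $b=a_1*\dots*a_n$, then \eqref{gibbs}, applied conditionally on $\Sigma X$, gives
\begin{equation}\label{fiber}
H(X|\Sigma X)+\sum_i\E\log a_i(X_i)\le\E\log b(\Sigma X).
\end{equation}
Applying \eqref{gibbs} to $\Sigma X$ and $b^2$, we obtain
\begin{equation}\label{var}
2H(X)-H(\Sigma X)+2\sum_i\E\log a_i(X_i)\le\log\|f_{a_1}\cdots f_{a_n}\|_2^2.
\end{equation}
Take for $a_i^2$ the distribution of $X_i$ and use H\"older's inequality. We see that every $n$-tuple in $\Lambda$ satisfies
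\begin{equation}\label{G}
D(X|F)\le n\,\omega(n)
\end{equation}
for any random variable $F$.

We record two consequences. First, if $V,U_1,\dots,U_n$ are independent and take values in $\Lambda$, then
\begin{equation}\label{single}
H(V|V+\Sigma U)\le2\omega(2n).
\end{equation}
Indeed, let $V^1,\dots,V^n$ be independent copies of $V$, independent of $U$. By the chain rule, and since adding independent noise cannot decrease conditional entropy,
$$
nH(V|V+\Sigma U)\le H\Big(V^1,\dots,V^n\Big|\sum_lV^l+\Sigma U\Big).
$$
By \eqref{G}, the right-hand side is at most $2n\omega(2n)$.

Second, $D(X|F)\ge D(X)-2I(X;F)+\sum_iI(X_i;F)$. So, for an $n$-tuple in $\Lambda$ with $D(X)\ge0$,
\begin{equation}\label{leak}
\sum_iI(X_i;F)\le2I(X;F)+n\,\omega(n).
\end{equation}

We call a function $a\ge0$ on $\Lambda$ {\it $m$-admissible} if $\|f_a\|_{2m}\le1$. For a tuple $X$ in $\Lambda\cup\{0\}$ we set
$$
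Q_a(X)=2H(X)-H(\Sigma X)+2\sum_i\E\log a(X_i),
$$
where zero coordinates contribute nothing to the last sum. Let $a$ be $m$-admissible and let $X$ have length $n\le m$. By \eqref{var}, $Q_a(X)\le0$ if $X$ takes values in $\Lambda$. In general,
\begin{equation}\label{zero}
Q_a(X)\le\log\|1+f_a\|_{2n}^{2n}\le2n\log2.
\end{equation}

For a random set of indices $J$, possibly depending on $X$, we denote by $X^J$ the tuple obtained by replacing $X_i$ with $0$ for all $i\notin J$.

\begin{prop}\label{delete}
Let $X$ be an $n$-tuple in $\Lambda$, let $a$ be $3n$-admissible, and let $\sigma$ be a probability distribution on $\Lambda$. Assume that $a$ and $\sigma$ are positive at all values of the coordinates of $X$. Then, for every random set $J$,
\begin{equation}\label{del1}
Q_a(X^J)\ge2Q_a(X)-5n
\end{equation}
and
\begin{equation}\label{del2}
\E\sum_{i\in J}\log\frac{\sigma(X_i)}{a(X_i)^2}\le\omega(n)\,\E|J|-2Q_a(X)+7n.
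\end{equation}
\end{prop}

\begin{proof}
The $2n$-tuple $X^*=(X^{J^c},X^J)$ determines $X$ and has the same sum, so $Q_a(X^*)\ge Q_a(X)$. Proposition~\ref{split} gives a $3n$-tuple $Y$ with $D(X^J)+D(Y)\ge2D(X^*)$. The difference $Q_a-D$ is a sum of terms depending only on the distributions of single coordinates. Hence $Q_a(X^J)+Q_a(Y)\ge2Q_a(X^*)$ as well, and \eqref{del1} follows from \eqref{zero}.

The function $a'=(e^{-\omega(n)}\sigma)^{1/2}$ is $n$-admissible, so $Q_{a'}(X^J)\le2n\log2$. Subtracting \eqref{del1} from this inequality gives \eqref{del2}.
\end{proof}

\subsection{Extremal tuples with a prescribed marginal}
\label{extremal}

Fix a probability distribution $\pi$ on $\Lambda$. A {\it $\pi$-tuple} is a tuple all of whose coordinates have distribution $\pi$. Put
$$
w(k)=\min\Big\{\sum_\gamma\pi(\gamma)\log\frac{\pi(\gamma)}{a(\gamma)^2}:\ a\text{ is $k$-admissible}\Big\}.
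$$
The function $w$ is nondecreasing, and $0\le w(k)\le\omega(k)$. The minimum is attained at a function $a_k$ with the same support as $\pi$ and with $\|f_{a_k}\|_{2k}=1$. For a $\pi$-tuple $X$ of length $n$ we have
\begin{equation}\label{Dw}
Q_{a_m}(X)=D(X)-n\,w(m),\qquad\text{and hence}\qquad D(X)\le n\,w(n).
\end{equation}

If $\|f_a\|_{2k}=1$, then the formula
\begin{equation}\label{law}
\Pb(X=x)=a(x_1)\cdots a(x_k)\,a^{*k}(x_1+\dots+x_k)
\end{equation}
defines an exchangeable $k$-tuple, and direct computation shows that $Q_a(X)=0$. Its marginal at $\gamma$ equals $\frac{a(\gamma)}{2k}\frac{\partial}{\partial a(\gamma)}\|f_a\|_{2k}^{2k}$. For $a=a_k$, the Lagrange multiplier condition says that this marginal is $\pi$. We denote the resulting $\pi$-tuple by $X^{(k)}$. Thus
$$
D(X^{(k)})=k\,w(k)\ge0.
$$
Formula \eqref{law} also yields the following {\it Markov property} of $X=X^{(k)}$: for each set of indices $B$, the subtuple $X_B$ is conditionally independent of the other coordinates given $\Sigma X_B$.

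\begin{defin}
An integer $k$ is {\it regular} if $w(n)\le w(k)+2\beta\log(n/k)$ for all $n\ge k$.
\end{defin}

Finally, we measure how often a coordinate of $X=X^{(k)}$ depends strongly on a small portion of the others. Let
$$
\xi_i=\log\frac{\Pb(X_i=\gamma\,|\,X_1,\dots,X_{i-1})}{\pi(\gamma)},\quad\text{evaluated at }\gamma=X_i.
$$
For $\tau\ge1$ put
\begin{equation}\label{eta}
\eta(\tau)=\max_{k:\ \omega(k)\le\tau}\ \frac1j\sum_{i=1}^j\Pb(\xi_i>\tau^3),\qquad\text{where }j=\lceil k/\sqrt\tau\,\rceil.
\end{equation}
The maximum of the empty set is taken to be $0$. By \eqref{tail},
\begin{equation}\label{eta0}
\eta(\tau)\le(\log|\Lambda|+1)/\tau^3.
\end{equation}

\section{Main results}

\begin{theorem}\label{main}
Let $1\le p<2$ and $\alpha=p/(2-p)$, and let $\Lambda\subset\Gamma$ be a $p$-Rider set, in particular, a $p$-Sidon set. Then $\Lambda$ is a $\Lambda(q)$-set for every $q<\infty$. Moreover, for each $\varepsilon>0$, all $q\ge2$ and all polynomials $f$ with spectrum in $\Lambda$,
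\begin{equation}\label{mainineq}
\|f\|_q\le Cq^{\alpha/2+\varepsilon}\|f\|_2,
\end{equation}
where $C$ depends only on $p$, $\varepsilon$ and the constant $C_0$ in \eqref{ER}.
\end{theorem}

Before proving the theorem, we derive two consequences.

\begin{cor}\label{dim}
For every set $\Lambda\subset\Gamma$,
$$
\dim\Lambda=\inf\Big\{\beta\ge1:\ \sup_{q\ge2}q^{-\beta/2}K_\Lambda(q)<\infty\Big\}.
$$
\end{cor}

\begin{proof}
Theorems A and \ref{main} show that the infimum does not exceed $\dim\Lambda$. Conversely, let $K_\Lambda(q)\le Cq^{\beta/2}$ with $\beta\ge1$. For a finite set $A\subset\Lambda$,
$$
\Big\|\sum_{\gamma\in A}\gamma\Big\|_q\le\big(Cq^{\beta/2}|A|^{1/2}\big)^{1/\beta}|A|^{1-1/\beta}=C^{1/\beta}\sqrt q\,|A|^{1-1/(2\beta)}.
$$
This is condition (d) of Theorem A with $\alpha=\beta$. Hence $\dim\Lambda\le\beta$.
\end{proof}

Recall that the norm of the exponential Orlicz space $\mathrm{Exp}L^s$ is equivalent to $\sup_{q\ge2}q^{-1/s}\|f\|_q$, and that every symmetric space on $[0,1]$ embeds into $L_1$ (see \cite[\S\,2.1]{AL}).

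\begin{cor}\label{symm}
Let $\Lambda$ be any subsystem of the Walsh system with $\dim\Lambda=\alpha\in(1,\infty)$. If a symmetric space $\mathfrak X$ contains $\mathrm{Exp}L^s$ for some $s<2/\alpha$, then $\Lambda$ is equivalent in $\mathfrak X$ to the canonical basis in $\ell_2$. This fails for $\mathfrak X=\mathrm{Exp}L^s$ if $s>2/\alpha$.
\end{cor}

\begin{proof}
The upper $\ell_2$-estimate in $\mathrm{Exp}L^s$ means exactly that $K_\Lambda(q)\le Cq^{1/s}$, so Corollary~\ref{dim} applies. The lower estimate follows from $\|f\|_2\le K_\Lambda(4)^2\|f\|_1$, which is a consequence of H\"older's inequality.
\end{proof}

The proof of Theorem~\ref{main} rests on three propositions. Inequality \eqref{ER} is used only in the first of them.

\begin{prop}\label{indep}
Let a finite set $\Lambda$ satisfy \eqref{ER}, and let $\beta_0>\alpha$. If $U_1,U_2,\dots$ are independent and identically distributed in $\Lambda$, then
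$$
u(n):=H(U_1|U_1+\dots+U_n)\le\beta_0\log n+C,\qquad n\in\mathbb N,
$$
where $C$ depends only on $\alpha$, $\beta_0$ and $C_0$.
\end{prop}

\begin{proof}
The function $u$ is nondecreasing and bounded. For $U=(U_1,\dots,U_n)$ the chain rule gives $H(U|\Sigma U)=\sum_{i\le n}u(i)$.

Let $n\ge2$. Condition on $\Sigma U=s$ and apply \eqref{fiber} with $a_i=\sigma^{1/r}$, where $\sigma$ is the conditional distribution of $U_1$. By \eqref{ER}, $b(s)\le\|f_{a_1}\|_n^n\le(C_0\sqrt n)^n$. Averaging over $s$, we get
$$
\frac1n\sum_{i\le n}u(i)\le\Big(1-\frac1{2\alpha}\Big)u(n)+\log(C_0\sqrt n).
$$

Fix an integer $d\ge2$ with $1/(2\alpha)-1/d\ge1/(2\beta_0)$. Let $m$ maximize $u(m)-\beta_0\log m$, and take $n=dm$. Then $u(i)\ge u(m)\ge u(n)-\beta_0\log d$ for $i\ge m$. So the left-hand side above is at least $(1-1/d)u(n)-\beta_0\log d$. Consequently,
$$
u(m)\le u(n)\le2\beta_0\big(\log(C_0\sqrt{dm})+\beta_0\log d\big)=\beta_0\log m+C.
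$$
By the choice of $m$, the same bound holds for all positive integers.
\end{proof}

In the next two propositions we use the notation of \S\S\,\ref{moments} and \ref{extremal}. There $C$ denotes positive constants depending only on $\beta$, and ``large'' means larger than such a constant. In particular, nothing depends on $\Lambda$, $\mu$ or $\pi$.

By a {\it labelling} we mean a joint distribution of a pair $(U,F)$, where $U$ has distribution $\pi$. We denote by $\pi_F$ the conditional distribution of $U$ given $F$, and we put
$$
\kappa_F=I(U;F),\qquad u_F(n)=H(U_1|U_1+\dots+U_n,F),
$$
where, given $F$, the $U_l$ are independent with distribution $\pi_F$. The function $u_F$ is nondecreasing.

\begin{prop}\label{reduction}
Let $\lambda$ be large, and let $k$ be a regular integer with $\omega(k)\le\lambda$. Put $\Delta=\lambda^{19/20}+\lambda\eta(\lambda)$. Then there is a labelling such that
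$$
u_F(N)-\kappa_F\ge w(k)-C\Delta\qquad\text{for all }N\ge ke^{C\Delta}.
$$
\end{prop}

\begin{proof}
{\it Step 1. Removing strongly dependent coordinates.}
Let $X=X^{(k)}$, $a=a_{3k}$ and $\ell=\lceil k/\sqrt\lambda\,\rceil$. By \eqref{Dw} and regularity, $Q_a(X)\ge-Ck$. Put
$$
J=\{i\le\ell:\ \xi_i\le\lambda^3\},\qquad J'=\{1,\dots,\ell\}\setminus J.
$$
Then $\E|J'|\le\ell\,\eta(\lambda)$. Let $\bar X$ consist of the first $\ell$ coordinates of $X^J$, and let $\varphi=\log(\pi/a^2)$, so that $\E\varphi(X_i)=w(3k)\ge w(k)$. Apply \eqref{del1} to $J$, and \eqref{del2} to $J'$ with $\sigma=\pi$. Since $k\le\ell\sqrt\lambda$, we get
\begin{equation}\label{st1}
Q_a(\bar X)\ge-C\ell\Delta,\qquad\E\sum_{i\in J}\varphi(X_i)\ge\ell\,(w(k)-C\Delta).
\end{equation}

Let $\sigma_i$ be the distribution of $X_i$ given $i\in J'$. Replace the zero at each place $i\in J'$ of $\bar X$ by an independent sample from $\sigma_i$. This produces a $\pi$-tuple $\widetilde X$. Conditioning on $J$ and on the new samples gives
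$$
H(\widetilde X|\Sigma\widetilde X)\ge H(\bar X|\Sigma\bar X)-\ell.
$$
Next, $H(\widetilde X)\ge H(\bar X|J)+\sum_i\Pb(i\in J')H(\sigma_i)$ and $\sigma_i\le\pi/\Pb(i\in J')$. It follows that
$$
T(\widetilde X)\le\E\sum_{i\in J}\log\frac1{\pi(X_i)}-H(\bar X)+2\ell.
$$
The last two estimates and \eqref{st1} yield
\begin{equation}\label{st2}
D(\widetilde X)\ge Q_a(\bar X)+\E\sum_{i\in J}\varphi(X_i)-3\ell\ge\ell\,(w(k)-C\Delta).
\end{equation}
Moreover, by the definition of $J$,
$$
H(\bar X)\ge\sum_{i\le\ell}H(\bar X_i|X_1,\dots,X_{i-1})\ge\E\sum_{i\in J}\Big(\log\frac1{\pi(X_i)}-\lambda^3\Big).
$$
Hence $T(\widetilde X)\le\ell\,(\lambda^3+2)$.

{\it Step 2. Passing to an almost independent tuple.}
Put $M=\lambda^{9/10}$. For a $\pi$-tuple $W$ of arbitrary length $n$ let
$$
\Phi(W)=\frac{D(W)}n-3\beta\log_+\frac n{k\lambda}-M\log\Big(1+\frac{T(W)}n\Big).
$$
Since $D(W)/n\le\log|\Lambda|$, the maximum of $\Phi$ is attained. We fix a maximizer $W$, of length $n$.

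Concatenating independent copies of a tuple does not decrease $D/n$ and preserves $T/n$. A random permutation of the coordinates does not decrease $D$ and does not increase $T$. So we may assume that $n\ge k\lambda/2$ and that $W$ is exchangeable. Write $v=D(W)/n$ and $x=T(W)/n$.

By Step 1, $\Phi(W)\ge\Phi(\widetilde X)\ge w(k)-C\Delta$. On the other hand, $v\le w(n)\le w(k)+2\beta\log(n/k)$. Since $\Delta\le2\lambda$, these two bounds give
\begin{equation}\label{st3}
\begin{gathered}
v\ge w(k)-C\Delta,\qquad n\le ke^{C\Delta},\\
w(3n)\le w(k)+C\Delta,\qquad\omega(3n)\le C\lambda.
\end{gathered}
\end{equation}

By exchangeability, the numbers $t_i=I(W_i;W_1,\dots,W_{i-1})$ are nondecreasing. For $j<n$ write $W=(R,B)$, where $B$ is any block of $j$ coordinates, and put
$$
x_j=\frac{T(B)}j=\frac{t_1+\dots+t_j}j,\qquad g_j=\frac{H(B|R,\Sigma W)}j,\qquad\theta_j=\frac{x-x_j}{1+x}.
$$
Note that $0\le\theta_j<1$.

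Let $Y$ be the $\pi$-tuple given by Proposition~\ref{split}. It satisfies $T(Y)-(2n-j)x\le j(x-x_j)$. So the inequality $\Phi(Y)\le\Phi(W)$ and the concavity of the logarithm give
$$
D(Y)\le(2n-j)(v+3\beta)+jM\theta_j.
$$
Therefore, by \eqref{split1},
\begin{equation}\label{st4}
g_j-x_j\ge v-6\beta n/j-M\theta_j.
\end{equation}
In the other direction, $\Phi(B)\le\Phi(W)$ implies
$$
g_j-x_j\le D(B)/j\le v+M\log(1-\theta_j)\le v-M\theta_j-M\theta_j^2/2.
$$
Comparing the two bounds, we get
\begin{equation}\label{st5}
\theta_j^2\le12\beta n/(Mj).
\end{equation}

Let $m=\lfloor n/4\rfloor$. From $nx\ge3mx_m+(n-3m)t_{3m}$ and \eqref{st5} it follows that
\begin{equation}\label{st6}
t_{3m}-x_m\le4(x-x_m)\le C\lambda^{-9/20}(1+x).
\end{equation}
From now on let $j=\lceil n\lambda^{-13/20}\rceil$. Then $\theta_j\le C\lambda^{-1/8}$ by \eqref{st5}. The interval $(m,3m]$ contains at least $\lambda^{13/20}/C$ disjoint blocks $(c,c+j]$, and $t_{m+1}\ge x_m$. So, by \eqref{st6}, one of these blocks satisfies
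$$
t_{c+j}-t_{c+1}\le C\lambda^{-11/10}(1+x).
$$

Put $V=(W_{c+1},\dots,W_{c+j})$ and $F=(W_1,\dots,W_c)$. All pairs $(V_i,F)$ have the same distribution, and this will be our labelling. We have
\begin{gather*}
\frac{T(V|F)}j\le t_{c+j}-t_{c+1}\le C\lambda^{-11/10}(1+x),\\
\kappa_F=t_{c+1}\le x+C\lambda^{-9/20}(1+x).
\end{gather*}
Also, by \eqref{st4} and \eqref{st3},
$$
\frac{H(V|\Sigma V,F)}j\ge g_j\ge w(k)+x-C\lambda^{-1/8}(1+x)-C\Delta.
$$
By \eqref{G}, the left-hand side is at most $T(V|F)/j+\omega(j)$. As $\lambda$ is large, this forces $x\le C\lambda$. Consequently,
\begin{equation}\label{st7}
T(V|F)\le Cj\lambda^{-1/10},\qquad D(V|F)-j\kappa_F\ge j\,(w(k)-C\Delta).
\end{equation}

{\it Step 3. Passing to an independent tuple.}
Now take $a=a_{3n}$ and $\psi=\log(\pi_F/a^2)$. Then $\E\psi(V_i)=\kappa_F+w(3n)$. By \eqref{st7} and \eqref{st3}, the conditional version of $Q_a$ satisfies
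$$
Q_a(V|F)=D(V|F)-j\kappa_F-j\,w(3n)\ge-Cj\Delta.
$$

Using \eqref{marton} conditionally on $F$, couple $V$ with a tuple $\widehat V$ of conditionally independent samples from $\pi_F$. Let now $J=\{i:V_i=\widehat V_i\}$. By \eqref{st7}, $\E|J^c|\le Cj\lambda^{-1/20}$. Apply Proposition~\ref{delete} conditionally on $F$, with $\sigma=\pi_F$. Inequality \eqref{del1} for $J$ and inequality \eqref{del2} for $J^c$ give
\begin{equation}\label{st8}
Q_a(V^J|F)\ge-Cj\Delta,\qquad\E\sum_{i\in J}\psi(V_i)\ge j\,(\kappa_F+w(k)-C\Delta).
\end{equation}

Inequality \eqref{gibbs}, with the product of the distributions $(\pi_F+\delta_0)/2$ as $b$, shows that
$$
H(V^J|F)\le\E\sum_{i\in J}\log\frac1{\pi_F(V_i)}+j\log2.
$$
The analogous bound holds for $\widehat V^{J^c}$. The pair $(V^J,\widehat V^{J^c})$ determines $\widehat V$, and $H(\widehat V|F)=\E\sum_i\log(1/\pi_F(\widehat V_i))$. Adding the two bounds, we therefore get $I(V^J;\widehat V^{J^c}|F)\le2j\log2$. Hence
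\begin{align*}
j\,u_F(j)&\ge H(\widehat V|\Sigma\widehat V,F)\ge H(V^J|\Sigma V^J,\widehat V^{J^c},F)\\
&\ge H(V^J|\Sigma V^J,F)-2j\log2\\
&\ge Q_a(V^J|F)+\E\sum_{i\in J}\psi(V_i)-3j\log2.
\end{align*}
By \eqref{st8}, $u_F(j)-\kappa_F\ge w(k)-C\Delta$. It remains to recall that $j\le n\le ke^{C\Delta}$ and that $u_F$ is nondecreasing.
\end{proof}

The following proposition is the core of the paper. Its idea is to write many copies of a block of $X^{(k)}$ as the rows of an array. If the entries of a row depend strongly on one another, then the rows can be recognized after each column has been shuffled. The shuffle then creates additional entropy, and this produces a $\pi$-tuple that is too good to exist.

\begin{prop}\label{sparse}
For all large $\tau$ we have $\eta(\tau)\le C\tau^{-1/10}$.
\end{prop}

\begin{proof}
We will prove that, for large $\tau$,
\begin{equation}\label{rec}
\eta(\tau)\le C_1\big(\tau^{-1/10}+\eta(3\beta\tau^2)\big),
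\end{equation}
where $C_1$ depends only on $\beta$. This is enough. Indeed, put $\tau_0=\tau$ and $\tau_{s+1}=3\beta\tau_s^2$. By \eqref{eta0}, $C_1^s\eta(\tau_s)\to0$. So iteration of \eqref{rec} gives
$$
\eta(\tau)\le\sum_{s\ge0}C_1^{s+1}\tau_s^{-1/10}\le2C_1\tau^{-1/10}
$$
for large $\tau$.

Fix $k$ with $\omega(k)\le\tau$, and put
$$
X=X^{(k)},\quad j=\lceil k/\sqrt\tau\,\rceil,\quad B=\{1,\dots,j\},\quad\rho_i=\Pb(\xi_i>\tau^3).
$$
We have to estimate $\rho=j^{-1}\sum_{i\in B}\rho_i$. Since $\xi_1=0$, we may assume that $j\ge2$. Then $k/\sqrt\tau\le j\le2k/\sqrt\tau$. Note also that $\mu\le\tau$ and $\log k\le\tau$.

{\it Step 1. Choice of a labelling.}
Let $n_0=\lceil e^{\tau^2}\rceil$, and let $k^*$ maximize $w(n)-2\beta\log n$ over $n\ge n_0$. Then $k^*$ is regular. Moreover,
$$
0\le w(n_0)\le\omega(k^*)-2\beta\log(k^*/n_0),
$$
whence $\omega(k^*)\le2\mu+2\beta\log n_0\le\lambda:=3\beta\tau^2$.

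Apply Proposition~\ref{reduction} to $k^*$ and $\lambda$, with $\Delta=\lambda^{19/20}+\lambda\eta(\lambda)$. We obtain a labelling and an integer $N_0$, $k^*\le N_0\le k^*e^{C\Delta}$, such that the numbers $u=u_F(N_0)$ and $\kappa=\kappa_F$ satisfy $u-\kappa\ge w(k^*)-C\Delta$. Put $N=N_0\lceil\tau\rceil$ and $N_1=N\lceil\tau\rceil$. By \eqref{single} and the regularity of $k^*$,
\begin{equation}\label{par}
\begin{gathered}
\tau^2\le\log N\le C\tau^2,\qquad\omega(4N_1)\le C\tau^2,\qquad\kappa\le C\tau^2,\\
w(jN)\le u-\kappa+C\Delta.
\end{gathered}
\end{equation}
Below we use repeatedly that $\tau^{3/2}\le\Delta$.

{\it Step 2. The array.}
Attach to each coordinate $X_i$, $1\le i\le k$, a label $F_i$ according to the chosen labelling, independently given $X$. Then $I(X;F_B)=I(X_B;F_B)\le j\kappa$. Let $Z=\Sigma X_B$. Let $X^\circ$ be a copy of $X_B$ that has the same sum $Z$ and, given $Z$, is independent of $X$ and of the labels.

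Given $F_B$, take $N$ independent copies $(Z^l,X^{\circ l},X_B^l)$ of the triple $(Z,X^\circ,X_B)$. They form a vector $\mathbf Z$ and two $N\times j$ arrays $\mathbf X^\circ$ and $\mathbf X$. The $i$th columns of the arrays are denoted by $\mathbf X_i^\circ$ and $\mathbf X_i$. Let $S_i=\Sigma\mathbf X_i$ and $S=(S_i)_{i\in B}$.

We define two further arrays.
\begin{itemize}
\item $W$ is obtained from $\mathbf X^\circ$ by applying an independent uniform permutation to each column.
\item $W'$ is obtained by sampling, independently for each $i$, a new column from the conditional distribution of $\mathbf X_i$ given $(S_i,F_B)$.
\end{itemize}
Both $W$ and $W'$ are $\pi$-tuples of length $jN$, and both have the sum $\sum_lZ^l$. So, by \eqref{Dw},
\begin{equation}\label{up}
H(W,W')\le H(W)+H(W')-H(\Sigma W)\le jN\big(H(\pi)+w(jN)\big).
\end{equation}

On the other hand, $W$ and $W'$ are independent given $(\mathbf Z,F_B)$. Therefore
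\begin{equation}\label{low}
\begin{aligned}
H(W,W')&\ge H(W|F_B)+H(W'|\mathbf Z,F_B)\\
&=H(W|F_B)+H(S|\mathbf Z,F_B)+\sum_{i\in B}H(\mathbf X_i|S_i,F_B).
\end{aligned}
\end{equation}
We estimate the three terms in the next three steps.

{\it Step 3. The columns.} We claim that, for $i\in B$,
\begin{equation}\label{col}
H(\mathbf X_i|S_i,F_B)\ge N(u-C\Delta).
\end{equation}
Let $F'=F_{B\setminus\{i\}}$. By exchangeability, $I(X_l;F')$ is the same for all $l\notin B\setminus\{i\}$, and there are at least $k/2$ such indices. So \eqref{leak} gives
$$
I(X_i;F_B|F_i)\le I(X_i;F')\le\frac2k(2j\kappa+k\tau)\le C\tau^{3/2}.
$$

Let $\Xi$ be a sum of $N_0$ independent samples from $\pi_{F_i}$, independent of everything else given $F_i$. Then
$$
H(X_i|X_i+\Xi,F_B)\ge H(X_i|X_i+\Xi,F_i)-I(X_i;F_B|F_i)\ge u-C\tau^{3/2}.
$$
Applying \eqref{single} to each summand of $\Xi$, we also get
$$
H(\Xi|\Xi+S_i,F_B)\le CN_0\tau^2\le CN\tau.
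$$
Now \eqref{col} follows from \eqref{KV}, applied conditionally on $F_B$.

{\it Step 4. The shuffle.} We claim that
\begin{equation}\label{shuffle}
H(W|F_B)\ge N\,H(X^\circ|F_B)+jN(\rho\,\tau^2-C\Delta).
\end{equation}
Let $\pi_i^\circ$ be the conditional distribution of $X_i^\circ$ given $F_B$, and let
$$
\rho_i'=\Pb\big(\pi_i^\circ(X_i^\circ)>e^{\tau^3/2}\pi(X_i^\circ)\big).
$$
By the Markov property, $(X^\circ,X_{B^c})$ is distributed as $X$. Its mutual information with $F_B$ equals $I(Z;F_B)\le j\kappa$. So \eqref{leak} and \eqref{tail} give $\sum_{i\in B}\rho_i'\le Cj/\tau$.

Fix $i\in B$. Suppose that we know $F_B$, the unpermuted columns $\mathbf X_1^\circ,\dots,\mathbf X_{i-1}^\circ$ and the permuted column $W_i$. For each row $l$ we then know the set $A_l$ of all $\gamma$ such that
$$
\Pb\big(X_i=\gamma\,\big|\,X_s=X_s^{\circ l}\text{ for }s<i\big)>e^{\tau^3}\pi(\gamma)\quad\text{and}\quad\pi_i^\circ(\gamma)\le e^{\tau^3/2}\pi(\gamma).
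$$
The first condition implies $\pi(A_l)\le e^{-\tau^3}$, and then the second implies $\pi_i^\circ(A_l)\le e^{-\tau^3/2}$.

The entry $X_i^{\circ l}$ belongs to $A_l$ with probability at least $\rho_i-\rho_i'$. The rows are independent given $F_B$. So the probability that another entry of the column belongs to $A_l$ is at most $Ne^{-\tau^3/2}\le1/\tau$. Thus the position of $X_i^{\circ l}$ in $W_i$ can be guessed correctly with probability at least $\rho_i-\rho_i'-1/\tau$. By Fano's inequality, the conditional entropy of the permutation of the $i$th column is at most
$$
N\big(\log2+(1-\rho_i+\rho_i'+1/\tau)\log N\big).
$$
Its unconditional entropy is $\log N!\ge N\log N-N$. Hence, writing $\mathbf X_{<i}^\circ$ for the preceding columns,
$$
H(W_i|\mathbf X_{<i}^\circ,F_B)\ge H(\mathbf X_i^\circ|\mathbf X_{<i}^\circ,F_B)+N\big((\rho_i-\rho_i'-1/\tau)\log N-2\big).
$$
Since $H(W|F_B)\ge\sum_iH(W_i|\mathbf X_{<i}^\circ,F_B)$, summation over $i$ and \eqref{par} give \eqref{shuffle}.

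{\it Step 5. The column sums.} We claim that
\begin{equation}\label{sums}
H(S|\mathbf Z,F_B)\ge N\,H(X_B|Z,F_B)-CjN\Delta.
\end{equation}
We have
$$
H(S|\mathbf Z,F_B)=N\,H(X_B|Z,F_B)-H(\mathbf X|S,\mathbf Z,F_B).
$$
The subtracted entropy is at most $Nh$, where $h=H(X_B^1|S,\mathbf Z,F_B)$. So it suffices to show that $h\le Cj\Delta$. To this end we compare $\mathbf X$ with an array that has $k$ exchangeable columns.

Let $F=(F_1,\dots,F_k)$. We may assume that the arrays of Step 2 are independent of $F$ given $F_B$. Given $F$, take $N_1$ independent copies $U^1,\dots,U^{N_1}$ of the whole tuple $X$, independent of those arrays. Denote the columns of the new array by $\mathbf U_1,\dots,\mathbf U_k$, and their sums by $S_1',\dots,S_k'$. For a set of indices $B'$ let $\mathbf Z'_{B'}=(\Sigma U_{B'}^l)_{l\le N_1}$.

Put $\Xi=X_B^2+\dots+X_B^N\in\Gamma^B$ and $\mathcal H=(F,\mathbf Z,\mathbf Z_B')$. Given $\mathcal H$, the vectors $\Xi,U_B^1,\dots,U_B^{N_1}$ are independent. By the Markov property, the conditional distribution of $U_B^l$ depends only on $\Sigma U_B^l$ and $F_B$. Consequently,
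$$
H(U_B^l|U_B^l+\Xi,\mathcal H)=h\quad\text{for every }l.
$$
Applying \eqref{single} to each of the entries that make up $\Xi$, within its own column, we get $H(\Xi|\Xi+S_B',\mathcal H)\le CjN\tau^2$. Hence \eqref{KV}, applied in the group $\Gamma^B$ conditionally on $\mathcal H$, gives
\begin{equation}\label{h}
h\le\frac1{N_1}H(\mathbf U_B|S_B',\mathbf Z_B',F)+Cj\tau.
\end{equation}

Now let
$$
\mathcal G_c=(F,S_1',\dots,S_k',\mathbf U_1,\dots,\mathbf U_c),\qquad e_i=H(\mathbf U_i|\mathcal G_{i-1}).
$$
The pairs $(\mathbf U_i,F_i)$, $1\le i\le k$, are exchangeable, so the sequence $e_i$ is nonincreasing. By \eqref{G}, $e_1\le H(\mathbf U_1|S_1',F)\le CN_1\tau^2$. There are at least $\sqrt\tau/C$ disjoint blocks $B'=(c,c+j]$ in $\{1,\dots,k\}$. For one of them,
$$
e_{c+1}-e_{c+j}\le CN_1\tau^{3/2}.
$$

By exchangeability, the entropy in \eqref{h} does not change if $B$ is replaced by $B'$. By the Markov property, it still does not change if we condition in addition on all the columns outside $B'$. It is therefore at most $H(\mathbf U_{B'}|\mathbf Z'_{B'},\mathcal G_c)$.

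To bound the latter quantity, apply \eqref{G} to each row $U_{B'}^l$, conditionally on $\mathcal G_c$ and on the rows $U_{B'}^1,\dots,U_{B'}^{l-1}$. These rows have length $j$, and $\omega(j)\le\tau$. Sum over $l$, using the chain rule and the fact that conditioning decreases entropy. We obtain
$$
2H(\mathbf U_{B'}|\mathcal G_c)-H(\mathbf Z'_{B'}|\mathcal G_c)-\sum_{i\in B'}H(\mathbf U_i|\mathcal G_c)\le jN_1\tau.
$$
Here $H(\mathbf U_i|\mathcal G_c)=e_{c+1}$ for all $i\in B'$, while $H(\mathbf U_{B'}|\mathcal G_c)\ge je_{c+j}$. Thus
$$
H(\mathbf U_{B'}|\mathbf Z'_{B'},\mathcal G_c)\le j(e_{c+1}-e_{c+j})+jN_1\tau\le CjN_1\tau^{3/2}.
$$
Together with \eqref{h}, this gives $h\le Cj\Delta$ and proves \eqref{sums}.

{\it Step 6. Conclusion.}
By Proposition~\ref{split}, inequality \eqref{G} and the fact that $D(X)\ge0$,
$$
D(X_B)\ge-2k\,\omega(2k)\ge-Cj\tau^{3/2}.
$$
Since $I(X^\circ;F_B)\le I(Z;F_B)$, it follows that
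\begin{align*}
H(X^\circ|F_B)+H(X_B|Z,F_B)&\ge H(X_B)+H(X_B|Z)-I(X_B;F_B)\\
&\ge j\big(H(\pi)-\kappa-C\Delta\big).
\end{align*}
Substitute this estimate, \eqref{col}, \eqref{shuffle} and \eqref{sums} into \eqref{low}, and compare the result with \eqref{up}. We arrive at
$$
w(jN)\ge u-\kappa+\rho\,\tau^2-C\Delta.
$$
By \eqref{par}, $\rho\le C\Delta/\tau^2\le C\big(\tau^{-1/10}+\eta(3\beta\tau^2)\big)$. Taking the maximum over $k$ proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The constant term of $f$ is estimated by $\|f\|_2$, and the desired constant does not depend on $|\Lambda|$. So we may assume that $\Lambda$ is finite, nonempty and does not contain $0$. Put $\beta=\alpha+2\varepsilon$ and $\beta_0=\alpha+\varepsilon$, and define $\mu$ and $\omega$ as in \S\,\ref{moments}. It suffices to bound $\mu$ in terms of $\alpha$, $\varepsilon$ and $C_0$.

Let $k$ be an integer at which the maximum defining $\mu$ is attained. Replacing the coefficients of a polynomial by their moduli does not decrease its $L_{2k}$-norm. Hence there is a function $b\ge0$ on $\Lambda$ with $\|f_b\|_{2k}=1$ and $\|b\|_2^2=e^{-\omega(k)}$.

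Let $X$ be the tuple \eqref{law} constructed from $b$, and let $\pi$ be its marginal. Define $w$ and $\eta$ for this $\pi$. From $Q_b(X)=0$, \eqref{Dw} and \eqref{gibbs} we get
$$
w(k)\ge\frac{D(X)}k=\sum_\gamma\pi(\gamma)\log\frac{\pi(\gamma)}{b(\gamma)^2}\ge\omega(k).
$$
Since $w\le\omega$ everywhere, $w(k)=\omega(k)$ and $k$ is regular.

Put $\lambda=\omega(k)\ge\mu$. If $\lambda$ is not large, there is nothing to prove. Otherwise, Propositions~\ref{reduction} and \ref{sparse} give a labelling and an integer $N$ such that
$$
\lambda\le u_F(N)+C\lambda^{19/20},\qquad\log N\le\log k+C\lambda^{19/20}.
$$
Apply Proposition~\ref{indep} to each of the distributions $\pi_F$. Since $\beta\log k\le\lambda$, we obtain
$$
\lambda\le\beta_0\log k+C\lambda^{19/20}\le\frac{\beta_0}\beta\,\lambda+C\lambda^{19/20},
$$
where $C$ now depends on $\alpha$, $\varepsilon$ and $C_0$. As $\beta_0<\beta$, this bounds $\lambda$, and hence $\mu$.

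Thus $K_\Lambda(2n)\le e^{\mu/2}n^{\alpha/2+\varepsilon}$ for all $n\in\mathbb N$. Taking $n=\lceil q/2\rceil$ gives \eqref{mainineq}.
\end{proof}

\section{Concluding remarks}

\subsection{On additive energies}

Theorem~\ref{main} has a purely combinatorial consequence. Suppose that every finite subset $A$ of a set $\Lambda\subset\Gamma\setminus\{0\}$ contains a quasi-independent subset of cardinality at least $c|A|^{1/\alpha}$. Apply \eqref{mainineq} with $q=2k$ to $\sum_{\gamma\in A}\gamma$. It shows that the equation
$$
\gamma_1+\dots+\gamma_k=\gamma_1'+\dots+\gamma_k'
$$
has at most $(C_\varepsilon k^{\alpha+\varepsilon}|A|)^k$ solutions in $A$. For fixed $k$, this is within a constant factor of the number of trivial solutions. For comparison, \eqref{ER} gives only a bound of order $|A|^{k(2-1/\alpha)}$.

\subsection{On the exponent}

The number $\alpha/2$ in \eqref{mainineq} cannot be decreased, even for $p$-Sidon subsystems of the Walsh system. Indeed, for each $\alpha\ge1$ there is a fractional chaos of exact combinatorial dimension $\alpha$, and it is $2\alpha/(\alpha+1)$-Sidon \cite[Chapter~XIII]{Blei}. By Corollary~\ref{dim}, its constants $K_\Lambda(q)$ are not $O(q^s)$ for any $s<\alpha/2$.

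Our proof does not give \eqref{mainineq} with $\varepsilon=0$, because Proposition~\ref{reduction} involves the error $\Delta$, which grows with $k$. In this respect Theorem~\ref{main} is weaker than Rudin's theorem for $p=1$ and Blei's inequality \eqref{blei}, in the cases covered by those results. For the same reason, Corollary~\ref{symm} says nothing about the critical value $s=2/\alpha$.

\end{document}
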